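\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
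\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fy}{\mathfrak y}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{curl}

\begin{document}

\title[Smooth transonic vortex rings]{Smooth transonic vortex rings and vortex pairs for the compressible Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth travelling vortex rings in $\R^3$ and vortex pairs in $\R^2$ for the isentropic Euler system, in which the flow is supersonic in a shell around the center of each core and contains no shock. The maximal Mach number can be arbitrarily large. Such solutions exist at all large radii for a dense set of transonic core profiles, and we determine their speed. The problem is of mixed type with two sonic surfaces, and it involves small divisors. The main ingredient is the joint use of the stream function and the Helmholtz decomposition. It shows that, after a change of coordinates in the supersonic shell, the coupling between vorticity and sound is a perturbation of order zero. The core flow is obtained from the Nash--Moser theorem and is matched to the outer flow by a second Helmholtz decomposition.
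\end{abstract}

\maketitle

\section{Introduction}

The isentropic Euler system
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\rho_t+\Div(\rho\bu)=0,\\
&(\rho\bu)_t+\Div(\rho\bu\otimes\bu)+\nabla p=0
\end{aligned}\right.
\end{equation}
governs an inviscid gas with density $\rho$, velocity $\bu$ and pressure $p$. We work in $\R^n$, $n=2$ or $3$, with $p=\rho^\gamma/\gamma$ and $\gamma>1$. The sound speed is $c=\rho^{(\gamma-1)/2}$. A travelling vortex is a solution with compactly supported vorticity which moves without change of shape through gas at rest. In its own frame it satisfies
\begin{equation}\label{steady}
\left\{
\begin{aligned}
&\Div(\rho\bu)=0,\qquad \Div(\rho\bu\otimes\bu)+\nabla p=0\quad\text{in }\R^n,\\
&(\rho,\bu)\to(\rho_\infty,We_n)\quad\text{at infinity},
\end{aligned}\right.
\end{equation}
with $W\ne0$. The basic examples are the vortex ring and the vortex pair.

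For an incompressible fluid, steady rings were constructed by Fraenkel \cite{Fr} and by Fraenkel and Berger \cite{FB}. The speed of a thin ring with a general core was found in \cite{Fr,Sa}; see \cite{AW} for recent work. For a gas, Moore \cite{Mo} derived formally the first correction to the speed at small Mach number.

The system \eqref{steady} changes type where $|\bu|=c$, and the gas near the core of a strong vortex is supersonic. For flow past a profile, Morawetz \cite{Mor} showed that a shock-free supersonic pocket does not survive general perturbations of the profile. Computations suggest that vortices behave differently. Shock-free transonic flows with embedded vortices were found, numerically or by formal expansion, by Barsony-Nagy, Er-El and Yungster \cite{BEY}, by Moore and Pullin \cite{MP87} for a pair of hollow vortices, and in \cite{AMP,OP} for vortex arrays. In the axisymmetric case, Moore and Pullin \cite{MP98} continued Hill's vortex to finite Mach number and did not find a shock-free transonic solution. This leaves the question whether a travelling vortex, in particular a vortex ring, can be transonic and smooth.

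Smooth transonic flows have been constructed rigorously in nozzles \cite{WaX,WX} and near spiral flows in annular domains \cite{WXY,Spiral}. In these works the gas passes through a bounded domain. In the whole space there are the circular vortices in the plane. There are also the compactly supported flows of Gavrilov \cite{Ga}, which can be turned into compressible flows, as observed by Peralta-Salas and Slobodeanu. Both kinds can be made supersonic. However, they do not travel, their density is constant along streamlines, and Gavrilov's flows need swirl. We know of no existence proof for a smooth transonic travelling ring or pair.

In this paper we answer the question affirmatively, for rings without swirl and for pairs, with arbitrarily large Mach number. The supersonic region is a shell between two sonic surfaces. Mach lines are reflected back and forth between these surfaces and never leave the shell. This produces small divisors, as in the Dirichlet problem for the wave equation \cite{Jo}. The inverse of the linearized operator then gains no derivative on the velocity potential, so neither second order nor first order perturbations can be absorbed directly.

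We remove the second order perturbation in the shell by a change of coordinates. Its rotation number is kept fixed by one scalar parameter in the Bernoulli function. These devices are borrowed from KAM theory \cite{He,IPT}. The first order perturbation comes from the vorticity and from a conformal factor. To treat it we use the idea of Bae, Duan and Xie \cite{BDX}, who combined the Helmholtz decomposition with the stream function for subsonic Euler--Poisson flows. The stream function solves the transport equation for the Bernoulli function, even on closed streamlines. The Helmholtz decomposition splits the velocity into an acoustic potential, which carries the small divisors, and a vortical part, which is one derivative smoother. Correcting the velocity by a multiple of the acoustic potential then cancels all first order terms; see \eqref{cancel}.

Section \ref{S2} states the problem and the results. In Section \ref{S3} we reformulate the problem, state its solvability as Theorem \ref{T2}, and deduce Theorem \ref{T1}. The mixed type problem in the core is solved in Section \ref{S4}, and Theorem \ref{T2} is proved in Section \ref{S5}. Section \ref{S6} shows that the admissible core profiles are dense.

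\section{The Problem and Main Results}\label{S2}

Let $(s,\theta)$ be polar coordinates of $x\in\R^2$, with frame $e_s,e_\theta$. A circular flow $\bar\rho(s)$, $\bar u=v(s)e_\theta$ is steady if and only if $s\bar\rho'/\bar\rho=M^2$, where $M=v/c(\bar\rho)$. With the normalization $\bar\rho(\infty)=1$, it is determined by its Mach number:
\begin{equation}\label{back}
\bar\rho(s)=\exp\Big(-\int_s^\infty M^2\,\frac{ds'}{s'}\Big),\qquad v=M\bar\rho^{(\gamma-1)/2}.
\end{equation}

\begin{definition}
A circular flow \eqref{back}, smooth on $\R^2$, is a \emph{transonic background vortex} if there are $0<s_1<s_2<s_0$ and $\kappa_0>0$ such that
\begin{itemize}
\item[(i)] $v'(0)>0$, $v>0$ for $s>0$, and $v=\kappa_0/(2\pi s)$ for $s\ge s_0$;
\item[(ii)] $M>1$ in $(s_1,s_2)$, $M<1$ outside $[s_1,s_2]$, and $M'(s_1)M'(s_2)\neq0$.
\end{itemize}
\end{definition}

One may take for $M$ any smooth odd function which is positive for $s>0$, has $M'(0)>0$, satisfies (ii), and equals the Mach number of a potential vortex for large $s$. In particular $\max M$ can be any number greater than $1$.

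From now on $t=\log s$ and $t_i=\log s_i$. Set
\[
K=1-M^2,\qquad \Pi=\bar\rho v^2,\qquad Q=\Pi^{1/2}(\Pi^{-1/2})_{tt},
\]
let $k=\sqrt{M^2-1}$ on $[t_1,t_2]$, and define
\[
\Theta=\int_{t_1}^{t_2}k\,dt,\qquad \cH_m=-\der_t^2+(m^2-1)K+Q .
\]
Here $\Theta$ is the angle swept by a Mach line between the two sonic circles. Both $K$ and $Q$ tend to $1$ as $t\to\pm\infty$. Hence $\cH_m$ is self-adjoint on $L^2(\R,dt)$, with essential spectrum $[m^2,\infty)$.

\begin{definition}
A transonic background vortex is \emph{non-resonant} if there are $C,\tau>0$ such that
\begin{align}
&|\sin m\Theta|\ge C^{-1}m^{-\tau}&&\text{for all integers }m\ge1,\label{N1}\\
&\cH_m\text{ is invertible and }\|\cH_m^{-1}\|_{L^2\to L^2}\le C&&\text{for all integers }m\ge2.\label{N2}
\end{align}
\end{definition}

\begin{proposition}\label{Pdense}
Every transonic background vortex can be made non-resonant by a change of $M$ which is arbitrarily small in $C^\infty$ and is supported in a fixed compact subset of $(0,s_2)\setminus\{s_1\}$.
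\end{proposition}

The proof is given in Section \ref{S6}.

Write $y=(y',y_n)\in\R^n$. For $R>0$ we take the line $y'=-Re_1$ as the axis and use the meridian coordinates
\begin{equation}\label{mer}
x_1=|y'+Re_1|-R,\qquad x_2=y_n .
\end{equation}
The set $\{x=0\}$ is a circle of radius $R$ if $n=3$, and two points at distance $2R$ if $n=2$. The distance from $y$ to this set is $|x|$. A flow is \emph{meridional} if $\rho=\rho(x)$ and $\bu=u_1(x)\nabla x_1+u_2(x)\nabla x_2$. This means axisymmetric without swirl if $n=3$, and mirror symmetric if $n=2$. We identify $\bu$ with $u=(u_1,u_2)$.

\begin{problem}\label{Pb}
Find a meridional solution $(\rho,\bu)\in C^\infty(\R^n)$ of \eqref{steady}, with $\inf\rho>0$, compactly supported vorticity and $0<W<c(\rho_\infty)$, such that $|\bu|>c$ on a nonempty open set.
\end{problem}

\begin{theorem}\label{T1}
Let $n\in\{2,3\}$ and $\gamma>1$, and let $(\bar\rho,\bar u)$ be a non-resonant transonic background vortex. There is $R_0$ such that for every $R\ge R_0$, Problem \ref{Pb} has a solution with the following properties.
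\begin{itemize}
\item[(a)] (Profile) The vorticity is supported in $\{|x|\le s_0+1\}$, and $(\rho-\rho_\infty,\bu-We_n)\in L^2(\R^n)$. As $R\to\infty$, $(\rho,u)\to(\bar\rho,\bar u)$ in $C^\infty_{loc}(\R^2)$, and the circulation $\kappa$ around the core tends to $\kappa_0$.
\item[(b)] (Sonic surfaces) In the meridian half-plane the sonic set consists of two smooth closed curves, which converge to the circles $|x|=s_1$ and $|x|=s_2$. The flow is supersonic between them and subsonic elsewhere.
\item[(c)] (Speed) As $R\to\infty$, $W=\frac{\kappa}{4\pi R}(1+o(1))$ if $n=2$, and
\begin{equation}\label{speed}
W=\frac{\kappa}{4\pi R}\Big(\log 8R-\frac12+\mathfrak E+o(1)\Big)\quad\text{if }n=3,
\end{equation}
where
\[
\mathfrak E=\lim_{r\to\infty}\Big(\frac{4\pi^2}{\kappa_0^2}\int_0^r\bar\rho v^2s\,ds-\log r\Big).
\]
\end{itemize}
\end{theorem}

\begin{remark}
By Proposition \ref{Pdense}, every transonic background vortex is a limit of cross-sections of smooth travelling rings, and also of pairs. So Problem \ref{Pb} has solutions with arbitrarily large Mach number. After a Galilean transformation they are smooth solutions of \eqref{euler} for all time, with finite kinetic energy. With $\bar\rho$ replaced by $1$, \eqref{speed} is the formula of \cite{Fr,Sa}.
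\end{remark}

\begin{remark}
No large radius is excluded, because one scalar parameter in the Bernoulli function is adjusted to $R$. We do not claim uniqueness or dynamical stability. Our cores are thin and smooth, so the theorem does not cover the hollow cores of \cite{MP87} or the branch of Hill's vortex in \cite{MP98}.
\end{remark}

\section{Reformulation of the Problem}\label{S3}

\subsection{The core problem, the outer problem, and proof of Theorem \ref{T1}}
Set $\eps=1/R$ and $h=(1+\eps x_1)^{n-2}$. For planar fields let $w^\perp=(-w_2,w_1)$, $\nabla^\perp=(-\der_2,\der_1)$ and $\Curl w=\der_1w_2-\der_2w_1$. Let $H(i)=((\gamma-1)i)^{1/(\gamma-1)}$ be the density as a function of the enthalpy. Since $(u\cdot\nabla)u=\frac12\nabla|u|^2+(\Curl u)u^\perp$, a meridional flow solves the steady equations wherever
\begin{equation}\label{core}
h\rho u=\nabla^\perp\psi,\qquad \Curl u=h\rho B_\mu'(\psi),\qquad \rho=H\big(B_\mu(\psi)-\tfrac12|u|^2\big)
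\end{equation}
for some function $B_\mu$.

We choose $B_\mu$ as follows. Fix $M_*\in C_c^\infty(s_1,s_2)$ with $M_*\ge0$ and $M_*\not\equiv0$. For small $|\mu|$ let $(\rho_\mu,u_\mu=v_\mu e_\theta)$ be the vortex \eqref{back} with Mach number $M+\mu M_*$, and let $\psi_\mu=\int_{s_0}^s\rho_\mu v_\mu\,ds'$. Then $\psi_\mu$ is a smooth function of $(\mu,s^2)$ with positive derivative in $s^2$, and it is independent of $\mu$ for $s\ge s_0$. Hence there is $B_\mu(\psi)$, smooth in $\mu$ and $\psi\in\R$, with
\[
B_\mu(\psi_\mu)=\frac{\rho_\mu^{\gamma-1}}{\gamma-1}+\frac{v_\mu^2}2,\qquad B_\mu(\psi)=\frac1{\gamma-1}\quad\text{for }\psi\ge0 .
\]
The pair $(u_\mu,\psi_\mu)$ solves \eqref{core} with $\eps=0$. We call $(u,\psi)$ \emph{symmetric} if $u_1$ is odd and $u_2,\psi$ are even in $x_2$.

We use \eqref{core} in a large fixed disc $D=\{|x|<L\}$. The outer flow is described in $\R^n$. For $\eps=0$ we replace \eqref{mer} by its limit $x=(y_1,y_n)$. Put $d(y)=1+|x(y)|$, and let $\mathbb B_y$ be the open ball with center $y$ and radius $d(y)/2$. Let $\cX_\nu$ be the space of fields on $\R^n$ with finite norm
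\[
\|f\|_{(\nu)}=\sup_y d(y)^\nu\Big(\sup_{\mathbb B_y}|f|+d(y)^{1/2}[f]_{C^{1/2}(\mathbb B_y)}\Big).
\]
With $\Gamma$ the fundamental solution of $\Delta$, the gradient part of $f$ is
\[
\cQ f=f/n+{\rm p.v.}\,\nabla^2\Gamma*f .
\]
If $\omega=\Curl u$ is supported in $|x|\le s_0+1$, let $U_\omega$ be its Biot--Savart field. That is, $(U_\omega)_j=\sum_i\der_i\Gamma*(\der_i\bu_j-\der_j\bu_i)$, with the bracket extended by zero. One has $\Div\cQ f=\Div f$, $\Curl\cQ f=0$, $\Div U_\omega=0$ and $\Curl U_\omega=\omega$.

\begin{lemma}\label{Lw}
For $0<\nu<2$ and all small $\eps\ge0$,
\[
\|\cQ f\|_{(\nu)}\le C_\nu\|f\|_{(\nu)},\qquad \|U_\omega\|_{(1)}\le C\sup|\omega|,
\]
with constants independent of $\eps$. The points at distance more than $r\ge1$ from $y$ contribute at most $C_\nu r^{-\nu}\|f\|_{(\nu)}$ to $\cQ f(y)$, and at most $Cr^{-1}\sup|\omega|$ to $U_\omega(y)$.
\end{lemma}

\begin{proof}
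The set $\{|x|<\delta\}$ meets any ball of radius $r$ in measure at most $C\delta^2r^{n-2}$. So the integral of $d^{-\nu}$ over the ball is at most $C_\nu r^{n-\nu}$. A dyadic shell of radius $r$ about $y$ therefore contributes at most $C_\nu r^{-\nu}\|f\|_{(\nu)}$ to $\cQ f(y)$, and at most $Cr^{-1}\sup|\omega|$ to $U_\omega(y)$. For the gradients there is an extra factor $r^{-1}$. We sum over $r\ge d(y)/4$. The near part of $\cQ f$ is bounded by the scaled Schauder estimate. The near part of $U_\omega$ occurs only if $d(y)\le C$, and it is then bounded in $C^{1/2}$.
\end{proof}

Let $\zeta=\zeta_0(|x|/L)$, where $0\le\zeta_0\le1$ is smooth, equals $1$ on $[0,\frac13]$ and vanishes on $[\frac23,\infty)$. For small $U\in\R^n$ put
\[
\cN(U)=\Big(1-H\big(\tfrac1{\gamma-1}-\tfrac12|U|^2\big)\Big)U=O(|U|^3).
\]
If $|W|\le1/L$, $\|V\|_{(1)}\le C_0$ and $L$ is large, then
\begin{equation}\label{small}
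\|(1-\zeta)\,\cN'(We_n+V)\|_{(0)}\le C(1+C_0)^2L^{-2}.
\end{equation}
Given a solution of \eqref{core} in $D$, we seek a field $U$ on $\R^n$ through its Helmholtz decomposition
\begin{equation}\label{outer}
\begin{aligned}
&U=We_n+U_\omega+\cQ\big[\cF(U)-\cN(We_n)\big],\\
&\cF(U):=\zeta(1-\rho)\bu+(1-\zeta)\cN(U).
\end{aligned}
\end{equation}
Then $U-\cF(U)$ is divergence free in $\R^n$. The two problems are coupled by
\begin{equation}\label{match}
(U-\cF(U))\cdot e_s=\rho u\cdot e_s\quad\text{on }\der D .
\end{equation}

\begin{theorem}\label{T2}
Under the assumptions of Theorem \ref{T1} there are $C_0$ and arbitrarily large $L$ with the following property. For every sufficiently small $\eps>0$ there are numbers $\mu,W$, a symmetric solution $(u,\psi)\in C^\infty(\overline D)$ of \eqref{core}, and a meridional field $U$ with $\|U-We_n\|_{(1)}\le C_0$, which satisfy \eqref{outer} and \eqref{match}. As $\eps\to0$, we have $(\mu,W)\to0$, $(u,\psi)\to(\bar u,\psi_0)$ in $C^\infty(\overline D)$, and $U\to\bar u$ locally uniformly.
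\end{theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix a large $L$ in Theorem \ref{T2}, and let $\eps$ be small. Then $\psi>0$ for $|x|\ge s_0+1$, so $\omega=0$ there.

Step 1. In $D$ we have $\Curl(U-u)=0$, so $U-u=\nabla\chi$. On the support of $1-\zeta$ we have $(1-\rho)u=\cN(u)$. Hence
\[
J:=U-\cF(U)-\rho u=\nabla\chi-(1-\zeta)\big(\cN(U)-\cN(u)\big).
\]
Since $\Div(hJ)=0$ in $D$ and $J\cdot e_s=0$ on $\der D$, we get $\int_DhJ\cdot\nabla\chi=0$. On the support of $1-\zeta$ both $U$ and $u$ are $O(1/L)$, so $J\cdot\nabla\chi\ge\frac12|\nabla\chi|^2$. Thus $U=u$ in $D$.

In $\{y:|x|>2L/3\}$, which contains the axis, $U$ is a small H\"older continuous solution of $\Curl U=0$, $\Div(U-\cN(U))=0$. This is a uniformly elliptic equation for a local potential, so $U$ is smooth there. Set $\bu=U$, and $\rho=H(\frac1{\gamma-1}-\frac12|U|^2)$ for $|x|\ge L$. This is a smooth solution of \eqref{steady} with $\inf\rho>0$. The convergence in (a) follows from Theorem \ref{T2} and elliptic regularity. It implies (b), because $K$ has simple zeros and $|U|=O(1/L)$ outside $D$.

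The field $V=U-We_n$ solves $V=U_\omega+\cQ f_0+\cQ[AV]$, where $f_0$ has compact support and
\[
A=(1-\zeta)\int_0^1\cN'(We_n+\tau V)\,d\tau .
\]
By \eqref{small} and Lemma \ref{Lw}, the operator $\cQ[A\,\cdot\,]$ has norm at most $\frac12$ on $\cX_1$ and on $\cX_{7/4}$. For fixed $\eps>0$, $U_\omega$ belongs to $\cX_{7/4}$, since it decays like $|y|^{-2}$ or faster (for $n=2$ the total vorticity is zero). Hence $V\in\cX_{7/4}\subset L^2$. This proves (a).

Step 2. We prove (c), which also gives $W>0$. Constants may now depend on $L$. The bracket in \eqref{outer} equals $\cN'(We_n)V$ plus a field bounded in $\cX_{7/4}$ uniformly in $\eps$. So Lemma \ref{Lw} gives
\[
|V-U_\omega|\le C(W^2d^{-1}+d^{-7/4}).
\]
Let $U_*$ be the field of a filament of unit circulation on $\{x=0\}$. Put $\ell=R^{3/4}$ and let $L\le s\le\ell$. Moving the filament by $O(1)$ in the meridian plane changes its field by $O(s^{-2})$. Therefore
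\begin{equation}\label{Vexp}
V=\kappa U_*+O(W^2s^{-1}+s^{-7/4}).
\end{equation}
For $n=3$ the classical formula \cite[Art.~161]{La} gives $hU_*=\nabla^\perp\psi_*$ with
\[
\psi_*=-\frac{\sqrt h}{2\pi}\Big(\log\frac{8R\sqrt h}{s}-2\Big)+O(\eps^2s^2\log R),
\]
and this expansion may be differentiated. For $n=2$, $\psi_*=\frac1{2\pi}\log(s/|x+2Re_1|)$. In both cases
\begin{equation}\label{fil}
2\pi U_*=\Big(\frac1s-\frac\eps2\Lambda_1\cos\theta\Big)e_\theta-\frac\eps2\Lambda_2\sin\theta\,e_s+O(\eps^2s\log R),
\end{equation}
where $\Lambda_1=\Lambda_2+1=\log(8R/s)$ if $n=3$, and $\Lambda_1=\Lambda_2=1$ if $n=2$.

With $p_\infty=p(\rho_\infty)$, the radial momentum equation reads
\[
\Div\big(h\rho u_1u+h(p-p_\infty)e_1\big)=(n-2)\eps(p-p_\infty).
\]
We integrate it over $|x|<\ell$. For $s\ge L$, Bernoulli's law gives $\rho=1+O(W^2+s^{-2})$ and
\begin{equation}\label{pexp}
p_\infty-p=WV_2+\tfrac12|V|^2+O\big((W^2+s^{-2})(|W|s^{-1}+s^{-2})\big).
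\end{equation}
Up to an error of the same order, the boundary integrand is
\[
h\big(-WV\cdot e_\theta+V_1V\cdot e_s-\tfrac12|V|^2\cos\theta\big).
\]
The circulation of $V$ on $|x|=\ell$ is $\kappa$. Inserting \eqref{Vexp} and \eqref{fil} in the quadratic terms, we obtain
\begin{equation}\label{bal}
\begin{aligned}
\kappa W={}&\frac{\kappa^2\eps}{8\pi}\big(\Lambda_1(\ell)+\Lambda_2(\ell)-(n-2)\big)+(n-2)\eps\int_{|x|<\ell}(p_\infty-p)\,dx\\
&+O(W^2+|W|R^{-1/4})+o(\eps).
\end{aligned}
\end{equation}
For fixed $r\ge L$, \eqref{Vexp}--\eqref{pexp} give
\[
\int_{r<|x|<\ell}(p_\infty-p)\,dx=\frac{\kappa^2}{4\pi}\log\frac\ell r+O\big(|W|\ell+\eps\ell\log R+r^{-3/4}\big).
\]
Let $\bar p=p(\bar\rho)$, so that $s\bar p'=\bar\rho v^2$. By (a) and an integration by parts, the integral over $|x|<r$ converges to
\[
\pi r^2\big(\bar p(\infty)-\bar p(r)\big)+\pi\int_0^r\bar\rho v^2s\,ds .
\]
The first term tends to $\kappa_0^2/(8\pi)$ as $r\to\infty$. Hence the integral in \eqref{bal} equals
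\[
\frac{\kappa^2}{4\pi}\Big(\log\ell+\frac12+\mathfrak E\Big)+O(|W|\ell)+o(1).
\]
Since $W\to0$, \eqref{bal} first yields $|W|\le C\eps\log R$. All errors in \eqref{bal} are then $o(\eps)$, and (c) follows.
\end{proof}

\subsection{Framework for the proof of Theorem \ref{T2}}
For $a=(G,b,\fc)$, with $G$ a symmetric matrix field, $b$ a vector field and $\fc$ a function, define
\[
\cL_a(w,\phi)=\big(Gw+b\phi-\nabla^\perp\phi,\ \ \Curl w+b\cdot w-\fc\phi\big).
\]
The linearization of \eqref{core} with respect to $(u,\psi)$ is $\cL_a$ with
\begin{equation}\label{coef}
G=h\rho\Big(I-\frac{u\otimes u}{c^2}\Big),\quad b=\frac{h\rho B_\mu'}{c^2}u,\quad \fc=h\rho\Big(B_\mu''+\frac{(B_\mu')^2}{c^2}\Big).
\end{equation}
These coefficients are smooth at sonic points, unlike those of the equation for $\psi$ alone. It is essential that the same $b$ appears in both components. Let $a_0=(G_0,b_0,\fc_0)$ be the coefficients of the background vortex with $\eps=0$.

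The first step is to solve the Dirichlet problem in the core. We use the terminology of \cite{Ha}. A continuous map $P$ between graded Fr\'echet spaces is \emph{tame} if locally $\|P(f)\|_j\le C_j(1+\|f\|_{j+r})$ for a fixed $r$ and all large $j$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame.

\begin{proposition}\label{Pcore}
For all $L>s_0$ outside a countable set there is a smooth tame map $(\eps,g)\mapsto(u,\psi,\mu)$, defined for $\eps$ near $0$ and even $g$ near $0$ in $C^\infty(\der D)$, with the following properties.
\begin{itemize}
\item[(a)] The pair $(u,\psi)\in C^\infty(\overline D)$ is a symmetric solution of \eqref{core} with $\psi=\psi_0+g$ on $\der D$. The value of the map at $(0,0)$ is $(\bar u,\psi_0,0)$.
\item[(b)] If $g$ has mean zero, the derivative at $(0,0)$ in the direction $(0,g)$ is $(w,\phi,0)$, where $(w,\phi)$ is the unique smooth solution of $\cL_{a_0}(w,\phi)=0$ with $\phi=g$ on $\der D$.
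\end{itemize}
\end{proposition}

This is proved in Section \ref{S4}. The second step is to solve \eqref{outer} for given $(g,W)$ by contraction. The third step is to choose $(g,W)$ so that \eqref{match} holds. There we set the coefficient of $\cos\theta$ in $g$, which corresponds to a translation of the core, equal to zero, and $W$ takes its place as an unknown. These two steps are carried out in Section \ref{S5}.

\section{Proof of Proposition \ref{Pcore}}\label{S4}

We write $\|\cdot\|$, $\|\cdot\|_j$ and $|\cdot|_j$ for the $L^2$, $H^j$ and $C^j$ norms. Let
\[
\cA=\{s_1\le|x|\le s_2\},\qquad \fd(x)={\rm dist}(x,\cA).
\]
Fix closed concentric annuli $\cA\subset\cA_1\subset\cA_2\subset\cA_3\subset D\setminus\{0\}$, each in the interior of the next. Fix a radial cutoff $\zeta_1$ which equals $1$ near $\cA_2$ and is supported in the interior of $\cA_3$. Let $Z$ be the generator of rotations, which acts as $\der_\theta$ on polar components. A field has \emph{mode $m$} if $Z$ acts on it as $im$.

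\subsection{The linear problem of mixed type}
We study
\begin{equation}\label{lin}
\cL_a(w,\phi)=F=(f,\ff)\ \text{ in }D,\qquad \phi=0\ \text{ on }\der D .
\end{equation}
Let $\cY$ be the completion of $C^\infty(\overline D)$ in the rotation invariant Hilbert norm
\[
\|F\|_{\cY}^2=[F]^2+\|f\|^2_{H^1(D\setminus\cA_1)},\qquad [F]^2=\|f\|^2+\|\Div f\|^2+\|\ff\|^2 .
\]
Where $G>0$, the substitution $w=G^{-1}(f+\nabla^\perp\phi-b\phi)$ gives a second order elliptic equation for $\phi$. Hence for $a=a_0$,
\begin{equation}\label{ell}
\|\phi\|_{H^2(D\setminus\cA_2)}+\|w\|_{H^1(D\setminus\cA_2)}\le C(\|F\|_{\cY}+\|\phi\|).
\end{equation}
For a vector field $w$ put $w^t=s\,w\cdot e_s$ and $w^\theta=s\,w\cdot e_\theta$. In the polar frame $G_0=\bar\rho\,{\rm diag}(1,K)$, and for $a=a_0$ the system becomes
\begin{equation}\label{polar}
\begin{aligned}
&\bar\rho w^t+\der_\theta\phi=f^t,\qquad \der_t\phi=b_0^\theta\phi+\bar\rho Kw^\theta-f^\theta,\\
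&\der_tw^\theta=\der_\theta w^t-b_0^\theta w^\theta+s^2\fc_0\phi+s^2\ff .
\end{aligned}
\end{equation}
In each mode this is a regular linear ODE system for $(\phi,w^\theta)$ on $t\in\R$.

On a small disc about the origin the elliptic Dirichlet problem is uniquely solvable. So the homogeneous solutions of mode $m$ which are smooth at the origin are the multiples of one solution $(w_{(m)},\phi_{(m)})$. The radii $s>s_2$ at which $\phi_{(m)}$ vanishes are isolated. \emph{We choose $L$ so that $\phi_{(m)}\neq0$ on $\der D$ for every $m\in\Z$.} This excludes countably many values.

Then \eqref{lin} with $a=a_0$ is uniquely solvable in each mode. Indeed, we solve on the small disc, continue by \eqref{polar}, and subtract a multiple of $(w_{(m)},\phi_{(m)})$. This construction also gives
\begin{equation}\label{fixedm}
\|\phi\|+\|w\|\le C_m\|F\|_{\cY}.
\end{equation}

We use the Helmholtz decomposition
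\begin{equation}\label{helm}
w=\nabla\chi+\nabla^\perp\varpi,\qquad \Delta\varpi=\Curl w,\quad \varpi|_{\der D}=0,\quad \int_D\chi=0 .
\end{equation}

\begin{lemma}\label{Lmodel}
Let $a=a_0$, and let $F$ be a finite sum of smooth modes. The solution of \eqref{lin} satisfies
\begin{align}
&\|\phi\|+\|\chi\|+\|\nabla\varpi\|+\|\fd^2w\|+\|\fd^4\nabla w\|\le C\|F\|_{\cY},\label{model}\\
&\|w\|\le C(\|F\|_{\cY}+\|ZF\|_{\cY}).\label{model2}
\end{align}
\end{lemma}

\begin{proof}
Step 1. We show that in mode $m$, with $C$ independent of $m$,
\begin{equation}\label{modem}
\|\phi\|+(1+|m|)^{-1}\|w\|\le C\|F\|_{\cY}.
\end{equation}
By \eqref{fixedm} we may take $|m|$ large. Put $q=\bar\rho v$ and $\lambda^2=m^2-1$. The translation $\der_1(\bar u,\psi_0)$ is a homogeneous solution with $\phi=q\cos\theta$ and $w^\theta=v_t\cos\theta$. Thus
\[
q_t=b_0^\theta q+\bar\rho Kv_t,\qquad v_{tt}=v-b_0^\theta v_t+s^2\fc_0q .
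\]
By these identities, $\xi=\phi/q$ and $\eta=qw^\theta-v_t\phi$ satisfy
\begin{equation}\label{xieta}
\xi_t=\frac{K\eta}{\Pi}-\frac{f^\theta}q,\qquad \eta_t=\lambda^2\Pi\xi+imvf^t+r_0,
\end{equation}
where $r_0=v_tf^\theta+qs^2\ff$. We eliminate $\xi$ and use $\der_tf^t+imf^\theta=s^2\Div f$. For $\fy=\Pi^{-1/2}\eta$ this gives
\begin{equation}\label{schr}
-\Pi^{-1/2}\cH_m\fy=\frac{ims^2}{q}\Div f+im\Big(\frac1q\Big)_tf^t+\frac{f^\theta}q+\Big(\frac{r_0}\Pi\Big)_t .
\end{equation}

Suppose first that $(w,\phi)$ is supported in $\cA_3$. Then $\cH_m\fy=mg_1+\der_tg_2$ with $\|g_1\|+\|g_2\|\le C[F]$. For every $\fy\in H^2(\R)$,
\begin{equation}\label{en}
\|\fy_t\|^2\le\langle\cH_m\fy,\fy\rangle+Cm^2\|\fy\|^2 .
\end{equation}
With \eqref{N2} this gives $\|\der_t\cH_m^{-1}\|\le C|m|$, and by duality $\|\cH_m^{-1}\der_t\|\le C|m|$. Hence $\|\fy\|\le C|m|[F]$, and then $\|\fy_t\|\le Cm^2[F]$ by \eqref{en}. The second equation in \eqref{xieta} gives $\|\xi\|\le C[F]$. The definition of $\eta$ and the first equation in \eqref{polar} now yield
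\[
\|\phi\|+|m|^{-1}\|w\|\le C[F].
\]

In general, we apply this bound to $(\zeta_1w,\zeta_1\phi)$, for which
\[
\cL_{a_0}(\zeta_1w,\zeta_1\phi)=\zeta_1F+(-\phi\nabla^\perp\zeta_1,\ w\cdot\nabla^\perp\zeta_1).
\]
Since the first order operator $Z$ acts as $im$, \eqref{ell} implies
\[
\|\phi\|_{H^1(D\setminus\cA_2)}+\|w\|_{L^2(D\setminus\cA_2)}\le C|m|^{-1}(\|F\|_{\cY}+\|\phi\|).
\]
This controls both the commutator and $(1-\zeta_1)(w,\phi)$. For large $|m|$ the term $C|m|^{-1}\|\phi\|$ is absorbed, and \eqref{modem} follows.

Step 2. The modes are orthogonal, and $Z:H_0^1\to L^2$ is bounded. Summing \eqref{modem} therefore gives \eqref{model2} and
\[
\|\phi\|+\|w\|_{H^{-1}}\le C\|F\|_{\cY}.
\]
So $\Delta\varpi=\ff-b_0\cdot w+\fc_0\phi$ is bounded in $H^{-1}$, which bounds $\|\nabla\varpi\|$. Ne\v cas' inequality $\|\chi\|\le C\|\nabla\chi\|_{H^{-1}}$, valid for functions of mean zero, then bounds $\|\chi\|$.

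Step 3. We may take the solution real. Outside $\cA$ we have $G_0\ge C^{-1}\fd I$. Multiply the first equation of \eqref{lin} by $\fd^3w$. Using $\int\fd^3w\cdot\nabla^\perp\phi=-\int\phi\Curl(\fd^3w)$ and the second equation, we obtain
\[
\|\fd^2w\|^2\le C(\|f\|+\|\phi\|)\|\fd^2w\|+C\|\phi\|(\|\phi\|+\|\ff\|).
\]
This bounds $\|\fd^2w\|$.

Next take the divergence of the first equation, and use that equation again to eliminate $\nabla\phi$. On $\cA_3$ we find
\begin{equation}\label{dc}
\der_tw^t+K\der_\theta w^\theta=r_1,\qquad \der_tw^\theta-\der_\theta w^t=r_2,
\end{equation}
with $|r_i|\le C(|w|+|\phi|+|f|+|\Div f|+|\ff|)$. Thus $\|\fd^2r_i\|_{L^2(\cA_3)}\le C\|F\|_{\cY}$. Moreover,
\[
K|\der_\theta w^\theta|^2+|\der_\theta w^t|^2=r_1\der_\theta w^\theta-r_2\der_\theta w^t-\der_t(w^t\der_\theta w^\theta)+\der_\theta(w^t\der_tw^\theta).
\]
Integration against $\zeta_1^2\fd^7\,dt\,d\theta$ gives
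\[
\|\zeta_1\fd^4Zw\|^2\le C\|\zeta_1\fd^4Zw\|\,\|F\|_{\cY}.
\]
The $t$-derivatives are bounded by \eqref{dc}, and the region $D\setminus\cA_2$ is covered by \eqref{ell}.
\end{proof}

By density, the map $F\mapsto(w,\phi,\chi,\varpi)$ extends to $\cY$ with the bounds \eqref{model}. It commutes with rotations.

\begin{lemma}\label{Lpert}
There is $\delta_0>0$ with the following property. If $a$ is smooth, $G=G_0$ on $\cA$ and $|a-a_0|_4<\delta_0$, then \eqref{lin} has a unique solution in $C^\infty(\overline D)$ for every smooth right side. The solution is a smooth tame function of $a$ and the right side.
\end{lemma}

\begin{proof}
Step 1. Write $a-a_0=(G',b',\fc')$, and define $\beta$ by $\beta^\perp=b'$. For $F\in\cY$ let $(w,\phi)$ be the solution for $a_0$, decomposed as in \eqref{helm}. We correct the velocity to $w^\sharp=w+\chi\beta$. Then
\[
\cL_a(w^\sharp,\phi)=F+\cT_aF,\qquad \cT_aF=(f',\ff'),
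\]
where
\begin{equation}\label{cancel}
\begin{aligned}
f'&=G'w+\chi G\beta+\phi b',\\
\Div f'&=\Div(G'w)+\beta\cdot\big(G'w-G\nabla^\perp\varpi-b_0\phi+f\big)\\
&\qquad+\chi\Div(G\beta)+\phi\Div b',\\
\ff'&=b'\cdot\nabla^\perp\varpi+\chi(\Curl\beta+b_0\cdot\beta)-\fc'\phi .
\end{aligned}
\end{equation}
For $\Div f'$ we used $\nabla\chi=w-\nabla^\perp\varpi$ and
\[
b'\cdot\nabla\phi=-\beta\cdot\nabla^\perp\phi=-\beta\cdot(G_0w+b_0\phi-f).
\]
For $\ff'$ we used $\Curl(\chi\beta)=\chi\Curl\beta-b'\cdot\nabla\chi$ and $b'\cdot\beta=0$.

In \eqref{cancel} the field $w$ appears only together with $G'$. Since $G'$ vanishes on $\cA$, Taylor's formula gives $|G'|\le C|G'|_4\fd^4$ and $|\nabla G'|\le C|G'|_4\fd^3$. So all three lines are bounded in $L^2$ by \eqref{model}. On $D\setminus\cA_1$, \eqref{model} and the equations bound $w$, $\chi$ and $\phi$ in $H^1$. Therefore
\[
\|\cT_aF\|_{\cY}\le C|a-a_0|_4\|F\|_{\cY}\le\tfrac12\|F\|_{\cY}
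\]
for small $\delta_0$. Given a smooth $F^*$, put $F=(I+\cT_a)^{-1}F^*$. Then $(w^\sharp,\phi)$ solves \eqref{lin} with right side $F^*$ in the sense of distributions, and $\phi$ is $H^1$ near $\der D$ with zero trace.

Step 2. The operator $\cT_a$ is linear in $a-a_0$, except for the term $\chi G'\beta$. By the same estimates this term is bounded and bilinear in $(G',\beta)$. All terms are equivariant under rotations. Rotating the equation $F+\cT_aF=F^*$ shows that the orbit of $F$ under rotations is smooth in $\cY$. Leibniz' rule and interpolation give
\[
\|Z^jF\|_{\cY}\le C_j\Big(\|F^*\|_{j+1}+\sum_{i<j}|a-a_0|_{j-i+4}\|Z^iF\|_{\cY}\Big).
\]
By induction, interpolation, \eqref{model} and \eqref{model2},
\begin{equation}\label{ang}
\|Z^j(w^\sharp,\phi)\|\le C_j\big(\|F^*\|_{j+2}+|a|_{j+5}\|F^*\|_1\big).
\end{equation}

On $\cA_3$ we have $e_s\cdot Ge_s\ge C^{-1}$, so the radial component of the first equation can be solved for $(w^\sharp)^t$. The angular component, its $\theta$-derivative and the second equation then form a first order system
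\[
\der_t\mathbf v=A_1\der_\theta\mathbf v+A_0\mathbf v+A_2(F^*,ZF^*),\qquad \mathbf v=(\phi,\der_\theta\phi,(w^\sharp)^\theta).
\]
The matrices $A_i$ are smooth functions of $x$, $a$ and $\nabla a$. Each $t$-derivative can thus be exchanged for one $\theta$-derivative. Starting from \eqref{ang}, induction on the number of $t$-derivatives and the standard product estimates bound all derivatives on $\cA_3$. On $D\setminus\cA_1$ the equation for $\phi$ is uniformly elliptic. Together these give smoothness and, for a fixed $r$,
\[
\|(w^\sharp,\phi)\|_j\le C_j\big(\|F^*\|_{j+r}+|a|_{j+r}\|F^*\|_r\big).
\]

Step 3. On smooth pairs with $\phi|_{\der D}=0$, the operator $\cL_a$ is symmetric in $L^2$. Since it is surjective, it is injective. The last estimate and the identity $\cL_a^{-1}-\cL_{\tilde a}^{-1}=\cL_a^{-1}(\cL_{\tilde a}-\cL_a)\cL_{\tilde a}^{-1}$ show that the inverse is smooth tame.
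\end{proof}

\subsection{Coordinates in the supersonic shell}
To use Lemma \ref{Lpert} we must arrange $G=G_0$ on $\cA$. For an orientation preserving diffeomorphism $X$, with Jacobian matrix $X'$, put
\[
X^*G=\det X'\,(X')^{-1}(G\circ X)(X')^{-T}.
\]
The linearization of $(X,\sigma)\mapsto e^\sigma X^*G$ at $({\rm id},0)$ is
\[
\cK_G(Y,\sigma)=(Y\cdot\nabla)G-Y'G-G(Y')^T+(\Div Y+\sigma)G .
\]
For a symmetric matrix field $E$ on $\cA$, with entries $E_{ij}$ in the frame $(e_s,e_\theta)$, set
\[
\cI(E)=\int_0^{2\pi}\!\!\int_{t_1}^{t_2}\frac{E_{22}-KE_{11}}{\bar\rho\,k}\,dt\,d\theta .
\]

\begin{lemma}\label{Lkill}
On $C^\infty(\cA)$ one has $\cI\circ\cK_{G_0}=0$, and $\cK_{G_0}$ has a tame linear right inverse on $\ker\cI$.
\end{lemma}

\begin{proof}
The coordinates $(t,\theta)$ are conformal, so pulling back to them replaces a matrix by its entries in the polar frame. Let $Y=Y_1\der_t+Y_2\der_\theta$. The $(1,1)$ entry of $\cK_{G_0}(Y,\sigma)=E$ determines $\sigma$. The other two entries become
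\begin{equation}\label{kill}
\begin{aligned}
\der_tY_2+K\der_\theta Y_1&=r_1:=-E_{12}/\bar\rho,\\
2K\der_tY_1+K_tY_1-2K\der_\theta Y_2&=r_2:=(E_{22}-KE_{11})/\bar\rho .
\end{aligned}
\end{equation}
The second equation is
\begin{equation}\label{kY}
\der_t(kY_1)=k\der_\theta Y_2-r_2/(2k).
\end{equation}
Since $k(t_1)=k(t_2)=0$, it implies $\cI(E)=0$.

Conversely, let $\cI(E)=0$. For $P_\pm=Y_2\pm kY_1$ the system reads
\[
(\der_t\mp k\der_\theta)P_\pm=r_\pm:=r_1\mp r_2/(2k).
\]
Let $\Theta(t)=\int_{t_1}^tk$. The solutions with $P_+=P_-=P$ at $t=t_1$ are
\[
P_\pm(t,\theta)=P(\theta\pm\Theta(t))+\int_{t_1}^tr_\pm\big(t',\theta\pm(\Theta(t)-\Theta(t'))\big)\,dt'.
\]
The integrals converge because $1/k$ is integrable. The condition $P_+=P_-$ at $t=t_2$ takes the form
\[
P(\theta+\Theta)-P(\theta-\Theta)=r_3(\theta),
\]
where $|r_3|_j\le C_j|E|_j$ and $\int r_3\,d\theta=\cI(E)=0$. By \eqref{N1}, Fourier series give a unique solution of mean zero. Hence $|\der_\theta^jP_\pm|_0\le C_j|E|_{j+r}$ for a fixed $r$.

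It remains to bound the $t$-derivatives up to the sonic circles. On $[t_1,\frac12(t_1+t_2)]$ write $k=(t-t_1)^{1/2}\tilde k$, with $\tilde k$ smooth and positive. For $i=\pm1$ the operators
\[
J_ig=k^{-i-2}\int_{t_1}^tk^ig\,dt'=\tilde k^{-i-2}\int_0^1\tau^{i/2}(\tilde k^ig)\big(t_1+\tau(t-t_1)\big)\,d\tau
\]
are bounded on $C^j$ in the variable $t$, for every $j$. By \eqref{kY} and \eqref{kill},
\begin{align*}
Y_1&=-\tfrac12J_{-1}r_2-KJ_1\der_\theta Y_2,\\
\der_tY_1&=-\tfrac12\der_tJ_{-1}r_2+\der_\theta Y_2+\tfrac12K_tJ_1\der_\theta Y_2,\\
\der_tY_2&=r_1-K\der_\theta Y_1 .
\end{align*}
The first line bounds the $\theta$-derivatives of $Y_1$. The other two exchange each $t$-derivative for one $\theta$-derivative. Induction gives $|Y|_j\le C_j|E|_{j+r+1}$ on this half of $\cA$. The other half is treated by integrating from $t_2$, where $P_+-P_-$ also vanishes.
\end{proof}

\subsection{The nonlinear problem in the core}
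We use the implicit function theorem with quadratic error \cite[Part III, Theorem 3.3.1]{Ha}:

\smallskip
\emph{Let $\Psi(\mathbf p,\mathbf z)$ be a smooth tame map between tame Fr\'echet spaces, defined near a zero $(\mathbf p_0,\mathbf z_0)$. Suppose that there are smooth tame maps $\mathbf V(\mathbf p,\mathbf z)\mathbf h$, linear in $\mathbf h$, and $\mathbf Q(\mathbf p,\mathbf z)\{\cdot,\cdot\}$, bilinear, with
\begin{equation}\label{NM}
D_{\mathbf z}\Psi\,\mathbf V\mathbf h=\mathbf h+\mathbf Q\{\Psi,\mathbf h\}.
\end{equation}
Then there is a smooth tame map $\mathbf z(\mathbf p)$, defined near $\mathbf p_0$, with $\mathbf z(\mathbf p_0)=\mathbf z_0$ and $\Psi(\mathbf p,\mathbf z(\mathbf p))=0$.}
\smallskip

Spaces of smooth functions on compact manifolds with boundary are tame, and so are their tame direct summands. Nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame maps \cite[Part II]{Ha}.

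\begin{proof}[Proof of Proposition \ref{Pcore}]
Let $\cE$ be a Seeley extension operator in the radial variable from $\cA$ to $D$, whose values are supported in $\cA_1$. It is linear and tame, and it commutes with the reflection in $x_2$. The parameters are $\mathbf p=(\eps,g)$. The unknowns are
\[
\mathbf z=(u,\ \psi-\psi_0-\tilde g,\ \mu,\ Y,\ \sigma).
\]
Here $\tilde g$ is the harmonic extension of $g$, the second entry vanishes on $\der D$, and $Y,\sigma\in C^\infty(\cA)$. Put $X={\rm id}+\cE Y$, and write $\sigma$ also for $\cE\sigma$. With $\rho$ as in \eqref{core} and $a$ as in \eqref{coef}, define $\Psi=(\Psi_1,\Psi_2)$ by
\[
\Psi_1=\big(h\rho u-\nabla^\perp\psi,\ \Curl u-h\rho B_\mu'(\psi)\big),\qquad \Psi_2=(e^\sigma X^*G-G_0)\big|_{\cA}.
\]
This map is smooth tame, and it vanishes at $\mathbf p_0=0$, $\mathbf z_0=(\bar u,0,0,0,0)$. We verify \eqref{NM} for $\mathbf h=(F,E)$.

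Step 1. Let $\jmath=\det X'$, and set
\begin{align*}
T_1(w,\phi)&=\big(e^{-\sigma/2}(X')^Tw\circ X,\ \ e^{\sigma/2}\phi\circ X\big),\\
T_2(f,\ff)&=\big(e^{\sigma/2}\jmath\,(X')^{-1}f\circ X,\ \ e^{-\sigma/2}\jmath\,\ff\circ X\big).
\end{align*}
The chain rule gives $T_2\cL_a=\cL_{\tilde a}T_1$, where
\[
\tilde a=\big(e^\sigma X^*G,\ \ \jmath\,(X')^{-1}b\circ X+\tfrac12\nabla^\perp\sigma,\ \ e^{-\sigma}\jmath\,\fc\circ X\big).
\]
Near $(\mathbf p_0,\mathbf z_0)$ the triple $\hat a=\tilde a-(\cE\Psi_2,0,0)$ satisfies the assumptions of Lemma \ref{Lpert}. So $\mathbf V_1=T_1^{-1}\cL_{\hat a}^{-1}T_2$ is smooth tame, and
\begin{equation}\label{err1}
\cL_a\mathbf V_1F=F+T_2^{-1}\big((\cE\Psi_2)\tilde w,\,0\big),
\end{equation}
where $\tilde w$ is the vector component of $\cL_{\hat a}^{-1}T_2F$.

Step 2. For $\dot\mu\in\R$ put $(w,\phi)=\mathbf V_1(F-\dot\mu\,\der_\mu\Psi_1)$. Let $\dot E$ be the derivative of $\Psi_2$ in the direction $(w,\phi,\dot\mu,0,0)$. Then $\cI(\dot E)$ is affine in $\dot\mu$. At the base point $-\mathbf V_1\der_\mu\Psi_1=\der_\mu(u_\mu,\psi_\mu)|_{\mu=0}$, because $\psi_\mu$ is independent of $\mu$ on $\der D$. The coefficient of $\dot\mu$ there is
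\begin{equation}\label{twist}
\cI\Big(\der_\mu\big[\rho_\mu\,{\rm diag}\big(1,1-(M+\mu M_*)^2\big)\big]_{\mu=0}\Big)=-4\pi\int_{t_1}^{t_2}\frac{MM_*}{k}\,dt\neq0 .
\end{equation}
Near the base point we can therefore choose $\dot\mu$, linear in $(F,E)$, so that $\cI(E-\dot E)=0$.

Step 3. By Lemma \ref{Lkill}, solve $\cK_{G_0}(\hat Y,\hat\sigma)=E-\dot E$. On $\cA$ put $\dot Y=X'\hat Y$ and $\dot\sigma=\hat\sigma+\hat Y\cdot\nabla\sigma$. Since $(X\circ X_1)^*G=X_1^*(X^*G)$, the derivative of $\Psi_2$ in the direction $(0,0,0,\dot Y,\dot\sigma)$ is
\begin{equation}\label{err2}
\cK_{G_0+\Psi_2}(\hat Y,\hat\sigma)=E-\dot E+\cK_{\Psi_2}(\hat Y,\hat\sigma).
\end{equation}
Define $\mathbf V(F,E)=(w,\phi,\dot\mu,\dot Y,\dot\sigma)$. The errors in \eqref{err1} and \eqref{err2} are smooth tame, and bilinear in $\Psi_2$ and $(F,E)$. This proves \eqref{NM}.

The map $\Psi$ is equivariant under the reflection in $x_2$ combined with $u\mapsto-u$. At symmetric points \eqref{NM} thus remains true for symmetric $\mathbf h$ when $\mathbf V$ and $\mathbf Q$ are followed by the projections onto symmetric elements. The implicit function theorem in the symmetric subspaces gives (a).

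Step 4. Let $g$ have mean zero, and let $(w,\phi)$ be as in (b). It exists and is unique by Lemma \ref{Lpert}, and it has no mode $0$. Differentiating $\Psi_1=0$ shows that the derivative of $(u,\psi)$ is $(w,\phi)+\dot\mu\,\der_\mu(u_\mu,\psi_\mu)|_{\mu=0}$, where $\dot\mu$ is the derivative of $\mu$. Now differentiate $\Psi_2=0$ and apply $\cI$. This functional annihilates the nonzero modes and the range of $\cK_{G_0}$. Hence \eqref{twist} gives $\dot\mu=0$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

Let $\mathcal Z$ be the space of smooth even functions of $\theta$ with mean zero. Write $z\in\mathcal Z$ as
\[
z=g+W\cos\theta,\qquad \int_0^{2\pi}g\cos\theta\,d\theta=0 .
\]
Take a large $L$ allowed by Proposition \ref{Pcore}, and let $(u,\psi,\mu)$ be the core solution for $(\eps,g)$. We work on
\[
\cO=\{(\eps,z):0\le\eps\le\eps_1,\ z\in\mathcal Z,\ \|z\|_{j_0}\le\delta_1\}.
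\]
Here $j_0$ is large and $\eps_1,\delta_1$ are small, depending on $L$. By Proposition \ref{Pcore} they can be chosen so that on $\cO$:
\begin{itemize}
\item $|W|\le1/L$ and $\eps\le1/(4L)$;
\item $(\rho,u,\psi)$ is as close as we wish to $(\bar\rho,\bar u,\psi_0)$ in $C^2(\overline D)$, and $\psi>0$ for $|x|\ge s_0+1$;
\item for $\eps=0$, the first two derivatives of $g\mapsto(u,\psi,\mu)$ are bounded from the $H^{j_0}$ norm to the $C^2$ norm.
\end{itemize}

\emph{Step 1. The outer flow.} Since $(1-\bar\rho)\bar u\in\cX_1$, Lemma \ref{Lw} gives
\[
\big\|U_\omega+\cQ[\zeta(1-\rho)\bu-\zeta\cN(We_n)]\big\|_{(1)}\le C_0/2,
\]
with $C_0$ independent of $L$. The remaining term of \eqref{outer}, as a function of $V=U-We_n$, is
\[
\cQ\big[(1-\zeta)\big(\cN(We_n+V)-\cN(We_n)\big)\big].
\]
It vanishes at $V=0$. By \eqref{small} it has Lipschitz constant at most $\frac12$ on $\|V\|_{(1)}\le C_0$ if $L$ is large. So \eqref{outer} has a unique solution in this ball. By uniqueness it is meridional and symmetric.

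For $(\eps,z)=0$ the solution is $\bar u$. Indeed, $\bar u$ and $(1-\bar\rho)\bar u$ are divergence free, so Liouville's theorem gives $U_\omega=\bar u$ and $\cQ[(1-\bar\rho)\bar u]=0$.

For $|x|>2L/3$ the field $U$ solves the elliptic system $\Curl U=0$, $\Div(U-\cN(U))=0$. All its derivatives near $\der D$ are thus bounded uniformly on $\cO$. Define $\hat g\in\mathcal Z$ by
\[
\der_\theta\hat g=-Lh\,(U-\cF(U))\cdot e_s\quad\text{on }\der D ;
\]
the right side is odd in $\theta$. Put $\cG_\eps(z)=\hat g+W\cos\theta$. Then $\|\cG_\eps(z)\|_j\le C_j$ on $\cO$ for every $j$. Condition \eqref{match} is equivalent to $\cG_\eps(z)=z$.

\emph{Step 2. Continuity.} Let $(\eps_i,z_i)\to(\eps,z)$ in $\cO$, with $z_i\to z$ in $C^\infty$; we allow $\eps=0$. The core solutions converge in $C^\infty(\overline D)$. A subsequence of the fields $V_i$ converges in $C^{1/4}_{loc}(\R^n)$ to a field $V$ with $\|V\|_{(1)}\le C_0$. The tail bounds in Lemma \ref{Lw} allow us to pass to the limit in \eqref{outer}. By uniqueness the whole sequence converges to the solution for $(\eps,z)$. With the bounds of Step 1, this shows that $(\eps,z)\mapsto\cG_\eps(z)$ is continuous into $C^\infty$.

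\emph{Step 3. Linearization at $\eps=0$.} For $\eps=0$ the problem is planar in both dimensions. The right side of \eqref{outer} has bounded second derivatives in $(z,V)$, and it is a uniform contraction in $V$. Hence
\begin{equation}\label{taylor}
\|\cG_0(z)-\cS z\|\le C\|z\|_{j_0}^2,
\end{equation}
where the linear map $\cS$ is obtained from the solution $\dot U\in We_2+\cX_1$ of
\[
\dot U=We_2+U_{\Curl w}+\cQ\dot\cF,\qquad \dot\cF=\zeta(w-G_0w-b_0\phi)+(1-\zeta)(I-G_0)\dot U .
\]
Here $(w,\phi)$ is given by Proposition \ref{Pcore}(b). We used that $\cN'(0)=0$, and that $\cN'(\bar u)=I-G_0$ and $b_0=0$ on the support of $1-\zeta$.

This linear problem commutes with rotations, and $e_2$ consists of the modes $\pm1$. So $\cS\cos m\theta=\mathfrak s_m\cos m\theta$ for $m\ge1$. Elliptic regularity near $\der D$ gives $\|\cS z\|_j\le C_j\|z\|_{j_0}$ for all $j$. In particular $\mathfrak s_m\to0$.

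We claim that $\mathfrak s_m\ne1$. Suppose that $\cS z=z$ for $z=\cos m\theta$. In $D$ the field $\dot U-w$ is a gradient. The field
\[
\dot U-\dot\cF-(G_0w+b_0\phi)=\big(\zeta I+(1-\zeta)G_0\big)(\dot U-w)
\]
is divergence free, with zero normal component on $\der D$. The matrix on the right is positive definite, so $\dot U=w$ in $D$. Extend $w$ by $\dot U$, and extend $\phi$ by $\nabla^\perp\phi=\dot U-\dot\cF$. Then $\cL_{a_0}(w,\phi)=0$ on $\R^2$, and $w-We_2=O(1/s)$.

If $m=1$, then $g=0$ and $W=1$. So $(w,\phi)$ vanishes in $D$, and hence everywhere by \eqref{polar}. This contradicts $w\to e_2$.

If $m\ge2$, then $W=0$. So $w^t$ and $w^\theta$ are bounded, and $\phi$ is bounded by the first equation in \eqref{polar}. For the component of mode $m$, the function
\[
\fy=\bar\rho^{1/2}w^\theta-\bar\rho^{-1/2}(v_t/v)\phi
\]
is thus bounded for $t\in\R$, and $\cH_m\fy=0$ by \eqref{schr}. The potential of $\cH_m$ tends to $m^2$ at both ends, so $\fy$ decays exponentially. By \eqref{N2}, $\fy=0$. Then $\phi=0$ by \eqref{xieta}, which contradicts $\phi=\cos m\theta$ on $\der D$.

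This proves the claim. Therefore $(I-\cS)^{-1}$ is bounded on $\mathcal Z$ in every $H^j$ norm.

\emph{Step 4. The fixed point.} The equation $\cG_\eps(z)=z$ is equivalent to
\[
z=\mathcal J_\eps(z):=(I-\cS)^{-1}\big(\cG_\eps(z)-\cS z\big).
\]
On $\cO$ we have $\|\mathcal J_\eps(z)\|_j\le C_j^*$ for all $j$. Interpolating between \eqref{taylor} and this bound for $j=4j_0$ gives
\begin{equation}\label{32}
\|\mathcal J_0(z)\|_{j_0}\le C\|z\|_{j_0}^{3/2}\le\tfrac12\|z\|_{j_0}\quad\text{for }\|z\|_{j_0}\le\delta,
\end{equation}
if $\delta\le\delta_1$ is small. The set
\[
\mathcal P=\{z\in\mathcal Z:\|z\|_{j_0}\le\delta,\ \|z\|_j\le C_j^*\text{ for all }j\}
\]
is convex and compact in $C^\infty$. By Step 2, $\mathcal J_\eps\to\mathcal J_0$ uniformly on $\mathcal P$. So for all small $\eps$, $\mathcal J_\eps$ maps $\mathcal P$ continuously into itself. The Schauder--Tychonoff theorem gives a fixed point $z_\eps$.

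Any limit point of $z_\eps$ as $\eps\to0$ is a fixed point of $\mathcal J_0$ in $\mathcal P$, and it is zero by \eqref{32}. Hence $z_\eps\to0$ in $C^\infty$. The convergence statements in Theorem \ref{T2} follow from Proposition \ref{Pcore} and Step 2. \qed

\section{Proof of Proposition \ref{Pdense}}\label{S6}

We change $M$ three times. If $M$ is changed only in a compact interval $I$ of the $t$-axis, then by \eqref{back} the function $\Pi=M^2\bar\rho^\gamma$ is unchanged to the right of $I$ and is multiplied by a constant to the left of $I$. So $K$ and $Q$ are unchanged outside $I$. In this section a prime denotes $\der_t$, and $\lambda=\sqrt{m^2-1}$.

\emph{Step 1. The angle.} Positive irrational numbers with rational square are dense in $(0,\infty)$. A small change of $k$ in a compact subinterval of $(t_1,t_2)$ therefore achieves
\[
\Theta=\pi\vartheta,\qquad \vartheta\notin\mathbb Q,\qquad l_0\vartheta^2\in\Z\ \text{ for some integer }l_0\ge1 .
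\]
Liouville's inequality gives \eqref{N1} with $\tau=1$. The later changes keep $\Theta$ fixed.

\emph{Step 2. Small eigenvalues for large $m$.} Let $\cH_m\fy=E\fy$ with $|E|\le1$ and $0\ne\fy\in L^2$ real, so that
\[
\fy''=(\lambda^2K+Q-E)\fy .
\]
We use the expansion at a simple turning point \cite[Chapter 11, Theorem 7.1]{Ol}. On a compact interval in which $t_1$ is the only zero of $K$, let $\varsigma$ be the smooth coordinate with $\varsigma\varsigma'^2=K$ and $\varsigma(t_1)=0$. There is a solution
\[
\fy_A=|\varsigma'|^{-1/2}\Big[{\rm Ai}(\lambda^{2/3}\varsigma)\big(1+\lambda^{-2}A_1\big)+\lambda^{-4/3}{\rm Ai}'(\lambda^{2/3}\varsigma)B_0+\text{error}\Big],
\]
and a solution $\fy_B$ of the same form with ${\rm Bi}$ in place of ${\rm Ai}$. The errors and their derivatives are $O(\lambda^{-3})$ relative to the envelopes of the leading terms and of their derivatives, uniformly for $|E|\le1$. The coefficients $A_1,B_0$ are smooth. The value $B_0(t)$ is affine in $E$, and it is determined by $K$ and $Q$ between $t_1$ and $t$.

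Fix $t_*<t_1$. For large $\lambda$ we have $(\fy\fy')'\ge0$ on $(-\infty,t_*]$, so $\fy\fy'\ge0$ at $t_*$. At that point $\fy_A'/\fy_A\sim\lambda\sqrt K$ and $\fy_B'/\fy_B\sim-\lambda\sqrt K$, while $\fy_A/\fy_B$ is exponentially small. So the coefficient of $\fy_B$ in $\fy$ is exponentially small relative to that of $\fy_A$. Inserting the asymptotics of the Airy function, we obtain on compact subsets of $(t_1,t_2)$
\[
\fy={\rm const}\cdot k^{-1/2}\Big[\cos\Big(\lambda\int_{t_1}^tk-\frac\pi4+\frac{\alpha_1(t,E)}\lambda\Big)+O(\lambda^{-2})\Big].
\]
Here $\alpha_1$ is affine in $E$ and is determined by $K,Q$ on $[t_1,t]$. Comparison with the Liouville--Green expansion shows that
\begin{equation}\label{phase}
\alpha_1'=\tfrac12\Big(k^{-1/2}(k^{-1/2})''+\frac{E-Q}k\Big).
\end{equation}

The same argument at $t_2$ gives a second formula for $\fy$, with phase $\lambda\int_t^{t_2}k-\frac\pi4+\alpha_2/\lambda$ and $\alpha_2'=-\alpha_1'$. Write $\alpha_1+\alpha_2=\fa_0+\fa_1E$. Adding the two phases at a zero of $\fy$ gives
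\[
\lambda\Theta+\frac{\fa_0+\fa_1E}\lambda\in\pi\big(\Z+\tfrac12\big)+O(\lambda^{-2}).
\]
Note that $\lambda=m-\frac1{2m}+O(m^{-3})$, and put $\fa=\fa_0-\Theta/2$. Suppose that $\cH_m$ has eigenvalues tending to $0$ along a sequence $m\to\infty$. Then there are integers $l=l(m)$ with
\[
m\big(m\vartheta-l-\tfrac12\big)=\frac{m^2\vartheta^2-(l+\frac12)^2}{\vartheta+(l+\frac12)/m}\longrightarrow-\frac{\fa}{\pi}.
\]
The numerator lies in $\frac1{4l_0}\Z$, and the denominator tends to $2\vartheta$. Consequently, if
\begin{equation}\label{lattice}
\fa\notin\frac{\pi}{8l_0\vartheta}\,\Z,
\end{equation}
then $\cH_m^{-1}$ exists and is uniformly bounded for all large $m$.

\emph{Step 3. Achieving \eqref{lattice}.} Choose a compact interval $I\subset(t_1,t_2)$ on which $0<k<1$. We vary $k$ in the interior of $I$, keeping $\int k$ fixed. We have
\[
(\log\Pi^{-1/2})'=-\frac{kk'}{1+k^2}-\frac\gamma2(1+k^2).
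\]
Integrate \eqref{phase} over $I$ by parts. Up to terms which do not change, $\fa$ equals
\[
-\frac18\int_I\Big(\frac{(1-k^2)^2}{k^3(1+k^2)^2}\,k'^2+\frac{\gamma^2(1+k^2)^2}{k}\Big)dt .
\]
Take $f_j=j^{-1}(f_0\sin jt)'$, where $f_0\not\equiv0$ is smooth and supported in the interior of $I$. Then $\int f_j=0$. For large $j$ the second variation of $\fa$ in the direction $f_j$ is at most $-C^{-1}j^2+Cj<0$. So $\fa$ is continuous and not locally constant along $k+\delta f_j$ at $\delta=0$. Hence \eqref{lattice} holds for some arbitrarily small $\delta$.

\emph{Step 4. Removing zero eigenvalues.} Take $f\in C_c^\infty(-\infty,t_1)$ with $f\ge0$ and $f\not\equiv0$, supported where $\gamma M^2<1$. Replace $M^2$ by $M^2+\delta f$, with $|\delta|$ so small that $M^2>0$ and $\gamma M^2<1$ still hold on the support of $f$. This changes neither $\Theta$ nor $\fa$. The operators $\cH_m$ depend analytically on $\delta$.

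Suppose that $\cH_m\fy=0$ for some $m\ge2$ and some $\delta$, with $\fy$ real and $\|\fy\|=1$. This eigenvalue is simple and isolated. In terms of $\eta=\Pi^{1/2}\fy$, the quadratic form of $\cH_m$ is
\[
\int\frac{\eta'^2+\lambda^2K\eta^2}{\Pi}\,dt .
\]
Since $\cH_m\fy=0$, the derivative of the eigenvalue in $\delta$ is the derivative of this form at fixed $\eta$. We have
\[
\der_\delta K=-f,\quad \der_\delta\log\Pi=\frac f{M^2}-\gamma\int_t^\infty f,\quad \frac{\eta'^2+\lambda^2K\eta^2}{\Pi}=\Big(\frac{\eta\eta'}\Pi\Big)'.
\]
After an integration by parts, the derivative of the eigenvalue is
\[
-\int\frac{f}{\Pi M^2}\big(\eta'^2-\gamma M^2\eta\eta'+\lambda^2\eta^2\big)\,dt<0 .
\]
So for each $m$, the values of $\delta$ at which $\cH_m$ is not invertible are isolated. Choose a small $\delta$ outside the countable union of these sets. Then $\cH_m$ is invertible for every $m\ge2$. Since \eqref{lattice} still holds, Step 2 applies to the new vortex, and \eqref{N2} follows. \qed

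\end{document}
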